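\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Doubly even codes and a construction of closed hyperbolic manifolds with non-zero $\alpha$-invariant}
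\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct closed hyperbolic spin manifolds with non-zero $\alpha$-invariant in every dimension $n\ge 9$ with $n\equiv1,2\pmod 8$. They are obtained by pulling back a flat manifold, defined by a doubly even self-dual code, to an arithmetic hyperbolic orbifold. Counting the isolated fixed points of an involution then determines their spin bordism class, which is that of Hitchin's exotic sphere. It follows that, for $n\ge2$, there is a closed hyperbolic spin $n$-manifold on which every Riemannian metric has a non-zero harmonic spinor if and only if $n\equiv1,2\pmod8$.
\end{abstract}

\section{Introduction}
A basic question of spin geometry asks when the topology of a closed spin $n$-manifold $M$ forces its Dirac operator to have a kernel. The answer is expressed by the spin bordism invariant $\alpha(M)\in KO_n$. By the index theorem and a theorem of Ammann, Dahl and Humbert \cite{ADH}, a connected $M$ has non-zero harmonic spinors for every metric exactly when $\alpha(M)\ne0$.

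Suppose that $M$ is hyperbolic. For $4\mid n$ the invariant is a multiple of the $\hat A$-genus, and it vanishes because the Pontryagin forms of $M$ do. For $n\equiv3,5,6,7\pmod 8$ the group $KO_n$ is zero. In the remaining dimensions $KO_n=\Z/2$, and $\alpha$ is not an integral of curvature.

\begin{prob}\label{problem}
Let $n\equiv1,2\pmod8$ and $n\ge2$. Is there a closed hyperbolic spin $n$-manifold $M$ with $\alpha(M)\ne0$?
\end{prob}

For $n=2$ the odd theta characteristics give examples (cf.~\cite{At}). We know of no earlier example with $n>2$. For $n\ge9$ there is a homotopy sphere $\Sigma^n$ with $\alpha(\Sigma^n)\neq0$, called a Hitchin sphere (cf.~\cite{Hi}, \cite[Chapter II, \S8]{LM}). Connected sums with it give negatively curved examples by Farrell and Jones \cite{FJ}, but these metrics are not hyperbolic.

Harmonic spinors for the hyperbolic metric itself were found in dimension four by Ratcliffe, Ruberman and Tschantz \cite{RRT}, who applied the $G$-spin theorem to the Davis manifold. Those spinors disappear for a generic metric. On the topological side, Martelli, Riolo and Slavich \cite{MRS} constructed closed orientable hyperbolic manifolds which are not spin, and Chen \cite{Ch} constructed closed hyperbolic manifolds which do not bound. These two results concern Stiefel--Whitney classes, and Stiefel--Whitney numbers do not detect $\alpha$.

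This paper answers Problem \ref{problem} in all the remaining dimensions. The construction is the following. Write $n=8k+1$ or $8k+2$, and let $E$ be the finite group generated by an orthonormal basis of $\R^n$ in the Clifford algebra. A doubly even self-dual code of length $8k$ gives a torsion-free subgroup $B$ of finite index in $\Z^n\rtimes E$ (cf.~\eqref{B-def}). For a suitable congruence lattice $\Gamma\subset\Spin(n,1)$, intersection numbers with $n$ families of hyperplanes give a surjection $\Phi:\Gamma\rtimes E\to\Z^n\rtimes E$. Our manifold is $M=\Phi^{-1}(B)\backslash\Hy^n$. The first result determines its bordism class (cf.~Theorems \ref{construction-thm} and \ref{class-thm}).

\begin{thm}
Let $n\ge9$ and $n\equiv1,2\pmod8$. Every commensurability class of closed arithmetic hyperbolic $n$-manifolds of simplest type contains spin manifolds $M$ of arbitrarily large injectivity radius with $\alpha(M)\ne0$. These manifolds are spin bordant to $\Sigma^n$.
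\end{thm}

The second result gives the consequence for harmonic spinors, and shows that the phenomenon is not confined to arithmetic manifolds (cf.~Theorems \ref{spinor-thm} and \ref{nonarith-thm}).

\begin{thm}
{\rm(1)} Let $n\ge2$. There is a closed connected hyperbolic spin $n$-manifold on which every Riemannian metric has a non-zero harmonic spinor if and only if $n\equiv1,2\pmod8$.\\
{\rm(2)} For every $n\ge9$ with $n\equiv1,2\pmod 8$ there is a non-arithmetic closed connected hyperbolic spin $n$-manifold which is spin bordant to $\Sigma^n$.
\end{thm}

Several ingredients come from earlier work. Cohomology classes dual to geodesic hypersurfaces go back to Millson \cite{Mi}, and the use of the spinor norm to control signs of intersections to Millson and Raghunathan \cite{MR}. For lifts of congruence groups to the spin group see also Long and Reid \cite{LR}. The equivariant map of degree one to a torus which underlies $\Phi$ is that of Charney and Davis \cite{CD}; we prove the version that we need. The idea of applying their hyperbolization to flat manifolds of diagonal type, so as to get hyperbolic manifolds with non-zero characteristic classes, appears in work of Bustamante, Reyes and Riolo \cite{BRR}. The relation between doubly even codes and abelian subgroups of spin groups is in Wood \cite{Wo}.

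A map of degree one need not preserve $\alpha$, as the collapse $\Sigma^n\to S^n$ shows. The new point is to choose $B$ so that $M$ has an involution whose isolated fixed points can all be listed, with their signs, and so that their number is the least positive one allowed by the index theorem.

The paper is organized in this way. Section 2 fixes notation for spinors and arithmetic groups. Section 3 expresses the mod 2 index through isolated fixed points. The manifolds are constructed in Section 4, and their fixed points are counted in Section 5. Section 6 deduces the theorems above.

\section{Basic notations}
Unless otherwise stated, $n=8k+1$ or $n=8k+2$ with $k\ge1$.

\subsection{Clifford algebras, Lie groups and the hyperbolic space}
Let $e_0,\dots,e_n$ be an orthogonal basis of $\R^{n,1}$ with $\langle e_0,e_0\rangle=-1$ and $\langle e_j,e_j\rangle=1$ for $j\ge1$. We realize $\Hy^n$ as the sheet of $\langle x,x\rangle=-1$ containing $o:=e_0$, and let $\R^n$ be the span of $e_1,\dots,e_n$. Clifford algebras are formed with the relation $v^2=-\langle v,v\rangle$, and $\Cl_n$ denotes that of $\R^n$.

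Let $G$ be the group generated in the Clifford algebra of $\R^{n,1}$ by the vectors $v$ with $\langle v,v\rangle=1$. Sending $v$ to the reflection in $v^\perp$ gives a surjection $g\mapsto\bar g$ from $G$ to the isometry group of $\Hy^n$, with kernel $\{\pm1\}$. We put $\det g:=\det\bar g$. The kernel of $\det$ is the connected group $G^0=\Spin(n,1)$. The stabilizer $K$ of $o$ is generated by the unit vectors of $\R^n$, and
\begin{equation}\label{twisted}
hvh^{-1}=\det(h)\,\bar hv\qquad(h\in K,\ v\in\R^n).
\end{equation}
We put
\[
E:=\langle e_1,\dots,e_n\rangle\subset K,\qquad \omega:=e_1e_2\cdots e_n .
\]
The finite group $E$ acts on $\R^n$ by sign changes. Since $n(n+1)/2$ is odd, $\omega^2=-1$. The element $\omega$ commutes with the even part of $\Cl_n$. It commutes with vectors of $\R^n$ for odd $n$, and anticommutes with them for even $n$. For $x=go$ with $g\in G^0$ the element
\[
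\omega_x:=g\omega g^{-1}
\]
therefore depends only on $x$. The two lifts of the point reflection at $x$ are $\pm\omega_x$.

\subsection{Spinors and the mod 2 index}
Let $\Delta$ be an irreducible complex $\Cl_n$-module. Its dimension is $2^{4k}$ for odd $n$ and $2^{4k+1}$ for even $n$. Throughout, $U$ denotes a tensor product of exterior powers of $\R^n$, possibly the trivial representation $\R$. The element $-1\in{\rm O}(n)$ acts on $U$ by a sign.

A $U$-valued spinor on $\Hy^n$ is a smooth function $\psi:G\to\Delta\otimes_\R U$ with $\psi(gh)=h^{-1}\psi(g)$ for $h\in K$. Let $\partial_j$ be the left invariant vector field on $G$ given by the transvection in the direction $e_j$. The twisted Dirac operator is
\[
(D_U\psi)(g)=\det(g)\sum_{j=1}^ne_j\cdot(\partial_j\psi)(g).
\]
For even $n$ we define the chirality operator by $(\varepsilon\psi)(g)=\det(g)\,(\varepsilon_o\otimes1)\psi(g)$, where $\varepsilon_o:=i\omega$ on $\Delta$ and $i=\sqrt{-1}$. It is an involution which anticommutes with $D_U$. For odd $n$ we put $\varepsilon=1$ and $\varepsilon_o=1$. By \eqref{twisted} both operators preserve the space of spinors. The group $G$ acts on this space by left translation, $-1\in G$ acts as the scalar $-1$, and
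\begin{equation}\label{commutation}
gD_U=\det(g)D_Ug,\qquad g\varepsilon=\det(g)^{n+1}\varepsilon g .
\end{equation}

By a \emph{spin lattice} we mean a torsion-free cocompact lattice $\Pi\subset G^0$. It does not contain $-1$, and $M=\Pi\backslash\Hy^n$ is a closed hyperbolic manifold with spin structure $\Pi\backslash G^0$. The spinors on $M$ are the $\Pi$-invariant spinors on $\Hy^n$. Let ${\cal H}_U$ be the kernel of $D_U$ on $M$, and put
\[
\ind(M,U):=\dim_\C\{\psi\in{\cal H}_U\mid\varepsilon\psi=\psi\}\bmod2 .
\]
By the real index theorem \cite{AS} (see also \cite[Chapter II, \S7 and Chapter III, \S16]{LM}), this is the value of the real vector bundle $U(TM)$ on the $KO$-fundamental class of $M$. In particular $\alpha(M)=\ind(M,\R)$.

\subsection{Arithmetic groups}
Let $F\subset\R$ be a totally real number field with ring of integers $\cO$. Let $q$ be an anisotropic quadratic form over $F$ of signature $(n,1)$ which is definite at all other real places. The closed arithmetic hyperbolic $n$-manifolds \emph{of simplest type} are those whose groups are commensurable with the group of integral isometries of such a form.

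Choose an orthogonal basis $v_0,\dots,v_n$ over $F$ and write $q(v_0)=-a_0$ and $q(v_j)=a_j$ for $j\ge1$, with all $a_j>0$. After rescaling the basis we may assume that
\begin{equation}\label{divisibility}
a_j\in\cO,\qquad a_0/a_j\in\cO\qquad(0\le j\le n).
\end{equation}
We identify $v_j$ with $\sqrt{a_j}\,e_j$. Put $L:=\bigoplus_j\cO v_j$ and let $\Lambda$ be the stabilizer of $L$ in $\SO(q)(F)$. It is a finitely generated cocompact lattice in $\SO(n,1)$. For a non-zero ideal $\fa\subset\cO$ let $\Lambda(\fa)$ be the kernel of the action of $\Lambda$ on $L/\fa L$.

\begin{defn}
A non-zero ideal $\fa$ is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(a)] $\fa\subset3\cO$, and $\fa$ is divisible by a prime $\fp$ of residue characteristic $p>n$.
\item[(b)] The spinor norm $\Lambda\to F^\times/F^{\times2}$ is trivial on $\Lambda(\fa)$.
\item[(c)] No non-zero $b\in\fa$ satisfies $|\rho(b)|\le2\max_{1\le j\le n}|\rho(a_j)|$ for all embeddings $\rho:F\to\R$.
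\end{enumerate}
\end{defn}

\begin{lem}\label{lift-lem}
\begin{enumerate}
\item Admissible ideals exist, and every non-zero ideal contained in an admissible one is admissible.
\item For admissible $\fa$ there is a spin lattice $\Gamma$, normalized by $E$, which maps isomorphically onto $\Lambda(\fa)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a prime $\fq$ of odd residue characteristic $l$, let $K(\fq)\subset\SO(q)(F_\fq)$ consist of the elements which preserve $L_\fq$ and act trivially on $L/\fq L$. This is a pro-$l$ group. Each of its elements is thus a square, and has trivial spinor norm.

The spinor norm takes finitely many values on the finitely generated group $\Lambda$. For each non-trivial value choose an odd prime $\fq$ at which it is not a square. Then (b) holds when $\fa$ is divisible by all these primes. Condition (c) excludes only finitely many elements of $\cO$. All three conditions pass to smaller ideals, and part 1 follows.

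By (b) every element of $\Lambda(\fa)$ has two lifts to $\Spin(q)(F)\subset G^0$. The inverse image of $K(\fp)$ in $\Spin(q)(F_\fp)$ is a profinite central extension of a pro-$p$ group by $\{\pm1\}$. It therefore equals $\{\pm1\}\times K'$, where $K'$ is its unique pro-$p$ Sylow subgroup. Let $\Gamma$ consist of the lifts which lie in $K'$, that is, of those lifts $\gamma$ for which $\gamma^{p^m}\to1$ $\fp$-adically as $m\to\infty$. Then $\Gamma\simeq\Lambda(\fa)$, and this group is torsion-free by (a) and Minkowski's lemma. Conjugation by $e_j$ coincides with conjugation by $v_j$, so it is defined over $F$. It covers conjugation by a reflection which preserves $L$. Hence it preserves $\Lambda(\fa)$, $K'$ and $\Gamma$.
\end{proof}

\section{A fixed point formula for the mod 2 index}
In this section $\Pi$ is a spin lattice normalized by $\omega$, and $M=\Pi\backslash\Hy^n$. Then $\omega$ induces an isometric involution of $M$, which reverses the orientation when $n$ is odd. Let $\tau$ be left translation by $\omega$ on the spinors of $M$. We have $\tau^2=-1$, and we put
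\[
{\cal L}(U):=\tr(\varepsilon\tau\mid{\cal H}_U).
\]

\begin{lem}\label{parity-lem}
Put $d=1$ for odd $n$ and $d=2$ for even $n$. Then ${\cal L}(U)/(di)$ is an integer, and its class modulo $2$ is $\ind(M,U)$.
\end{lem}

\begin{proof}
The operator $\tau$ commutes with $\varepsilon$. Let $a$ and $b$ be the multiplicities of its eigenvalues $i$ and $-i$ on $\{\psi\in{\cal H}_U\mid\varepsilon\psi=\psi\}$. Then $\ind(M,U)\equiv a+b\equiv a-b\pmod2$. For odd $n$ we have ${\cal L}(U)=i(a-b)$.

Let $n$ be even. Since $\Delta$ is the only irreducible complex $\Cl_n$-module, it has a conjugate linear automorphism $J$ commuting with $\Cl_n$. Applied pointwise to spinors, $J\otimes1$ commutes with $D_U$ and $\tau$ and anticommutes with $\varepsilon$. The multiplicities of $i$ and $-i$ on the part of ${\cal H}_U$ where $\varepsilon=-1$ are thus $b$ and $a$. Hence ${\cal L}(U)=2i(a-b)$.
\end{proof}

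For $x\in\Hy^n$ we define
\begin{equation}\label{sign-def}
s(x):=\begin{cases}1&\text{if }\omega_x\in\Pi\omega,\\-1&\text{if }-\omega_x\in\Pi\omega,\\0&\text{otherwise.}\end{cases}
\end{equation}
The first two cases exclude each other because $-1\notin\Pi$. The function $s$ is $\Pi$-invariant, and its support in $M$ is the finite set of isolated fixed points of the involution.

The next formula is a case of the $G$-spin theorem (cf.~\cite{AB}, \cite[Chapter III, \S14]{LM}) and of its analogue for orientation reversing involutions (cf.~\cite{Fr}). We give a direct proof, which treats both parities and shows that fixed components of positive dimension contribute nothing.

\begin{thm}\label{fixed-thm}
We have
\[
{\cal L}(U)=2^{-n}\,\tr(\varepsilon_o\omega\mid\Delta)\,\tr(-1\mid U)\sum_{x\in\Pi\backslash\Hy^n}s(x).
\]
\end{thm}

\begin{proof}
By \eqref{commutation} the operator $\varepsilon\tau$ anticommutes with $D_U$. Its trace on an eigenspace of $D_U^2$ with non-zero eigenvalue is therefore zero, and ${\cal L}(U)=\tr(\varepsilon\tau e^{-tD_U^2})$ for every $t>0$. For $\sigma\in G$ let $\kappa_t(\sigma,x)$ be the trace at $(x,x)$ of the kernel of $\varepsilon\sigma e^{-tD_U^2}$ on $\Hy^n$. Then
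\begin{equation}\label{unfold}
{\cal L}(U)=\int_{\Pi\backslash\Hy^n}\sum_{\sigma\in\Pi\omega}\kappa_t(\sigma,x)\,dx .
\end{equation}
From \eqref{commutation} we obtain
\begin{equation}\label{kappa-sym}
\kappa_t(-\sigma,x)=-\kappa_t(\sigma,x),\qquad
\kappa_t(g\sigma g^{-1},gx)=\det(g)^{n+1}\kappa_t(\sigma,x)\quad(g\in G).
\end{equation}
For $0<t\le1$ the Gaussian bound for the heat kernel (cf.~\cite{Do}) gives $|\kappa_t(\sigma,x)|\le Ct^{-n/2}\exp(-{\rm dist}(x,\sigma x)^2/(Ct))$. The orbits of $\Pi$ grow at most exponentially. So the total contribution to \eqref{unfold} of the $\sigma$ without fixed points tends to $0$ with $t$.

Suppose that $\sigma\in\Pi\omega$ has a fixed point. Since $-\sigma^2\in\Pi$ and $\Pi$ acts freely, $\bar\sigma^2=1$. Thus $\bar\sigma$ is the reflection in a totally geodesic subspace $Z$, whose codimension $m$ satisfies $(-1)^m=\det\sigma=(-1)^n$.

Assume first that $\dim Z>0$. We claim that $\kappa_t(\sigma,x)=0$ for every $x$. By \eqref{kappa-sym} we may conjugate so that $o$ is the point of $Z$ nearest to $x$. Then $\sigma=\pm u_1\cdots u_m$ for an orthonormal basis $u_1,\dots,u_m$ of the normal space of $Z$ at $o$. Let $u\in K$ be a unit vector tangent to $Z$ at $o$. The reflection $\bar u$ fixes $x$, and $u\sigma u^{-1}=(-1)^m\sigma=(-1)^n\sigma$. Now \eqref{kappa-sym} with $g=u$ reads $(-1)^n\kappa_t(\sigma,x)=(-1)^{n+1}\kappa_t(\sigma,x)$, which proves the claim.

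There remain the elements $\sigma=s(z)\omega_z$ with $s(z)\ne0$. The group $\Pi$ permutes them freely by conjugation. After unfolding, their contribution to \eqref{unfold} is
\[
\sum_{z\in\Pi\backslash\Hy^n}s(z)\int_{\Hy^n}\kappa_t(\omega,x)\,dx .
\]
In normal coordinates at $o$ the isometry $\bar\omega$ is $x\mapsto-x$. The leading term of the heat kernel (cf.~\cite[Chapter 2]{BGV}) shows that the integral tends to
\[
\int_{\R^n}(4\pi t)^{-n/2}e^{-|2x|^2/4t}\,dx=2^{-n}
\]
times the trace of $\varepsilon\omega$ on the fibre $\Delta\otimes U$ over $o$. That trace is $\tr(\varepsilon_o\omega\mid\Delta)\tr(-1\mid U)$.
\end{proof}

\section{Construction of the manifolds}
\subsection*{A flat manifold attached to a code}
We identify a word $c\in\F_2^n$ with its support, and write $|c|$ for its weight. Let $C\subset\F_2^{8k}\times\{0\}\subset\F_2^n$ be the direct sum of $k$ copies of the extended Hamming code of length $8$. It has dimension $r:=4k$, all its weights are divisible by $4$, and any two of its words meet in an even number of places. Note that $c_n=0$ for all $c\in C$.

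The products $e_c:=\prod_{j\in c}e_j$ with $c\in C$, taken in increasing order of $j$, therefore commute with each other and have square $1$. Choosing a basis of $C$, we obtain a homomorphism
\[
C\to E\cap G^0,\qquad c\mapsto\tilde c\in\{\pm e_c\}.
\]
Choose coordinates $j_1,\dots,j_r$ on which $C$ projects isomorphically, and put $j_0:=n$. Define a linear map $\lambda:C\to\F_2^n$ by $\lambda(c)_{j_{m-1}}=c_{j_m}$ for $1\le m\le r$, all other coordinates being zero. Inside the group $A:=\Z^n\rtimes E$, which acts on $\R^n$ by $(t,e)y=t+\bar ey$, we put
\begin{equation}\label{B-def}
B:=\{(2t,\tilde c)\mid c\in C,\ t\in\Z^n,\ t\equiv\lambda(c)\bmod2\}.
\end{equation}
Let $B^+$ be defined in the same way, but with no condition on the coordinate $t_{j_r}$.

\begin{lem}\label{flat-lem}
The sets $B$ and $B^+$ are torsion-free subgroups of $A$ which act freely on $\R^n$. We have $[B^+:B]=2$ and $[B:4\Z^n]=2^{4k}$. The element $(0,\omega)$ normalizes $B$.
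\end{lem}

\begin{proof}
Sign changes act trivially on $\Z^n/2\Z^n$ and $\lambda$ is linear. Hence $B$ and $B^+$ are groups, with the stated indices. Let $(2t,\tilde c)\in B^+$ be different from the identity. If $c=0$, it is a non-zero translation. Otherwise let $m\ge1$ be least with $c_{j_m}=1$, and put $j=j_{m-1}$. Then $c_j=0$ and $t_j$ is odd, so the element translates the $j$-th coordinate by $2t_j\ne0$. In both cases it has infinite order and no fixed point. Finally, conjugation by $(0,\omega)$ sends $(2t,\tilde c)$ to $(-2t,\tilde c)$.
\end{proof}

\subsection*{A map from the hyperbolic space to the Euclidean space}
Fix an admissible ideal $\fa$ and the group $\Gamma$ of Lemma \ref{lift-lem}. Put $W:=\Gamma E=\Gamma\rtimes E\subset G$. The stabilizer of $o$ in $W$ is $E$. For $1\le j\le n$ we introduce
\[
\cV_j:=\{v\in v_j+\fa L\mid q(v)=a_j\},
\]
and we write $P_v:=v^\perp\cap\Hy^n$. The set $\cV_j$ is preserved by $\Gamma$ and by $\bar e_l$ for $l\ne j$, while $\bar e_j\cV_j=-\cV_j$.

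\begin{lem}\label{hyperplane-lem}
\begin{enumerate}
\item The family of hyperplanes $\{P_v\}_{v\in\cV_j}$ is locally finite.
\item Let $v\in\cV_j$ and $w\in\cV_l$ satisfy $P_v\cap P_w\ne\emptyset$. Then $v=w$ if $j=l$, and $\langle v,w\rangle=0$ if $j\ne l$.
\item Let $w_j\in\cV_j$ for $1\le j\le n$, and suppose that a point $x$ lies on every $P_{w_j}$. Then there is $\gamma\in\Gamma$ with $\bar\gamma v_j=w_j$ for $1\le j\le n$, and $x=\gamma o$.
\end{enumerate}
\end{lem}

\begin{proof}
The $v\in\cV_j$ for which $P_v$ meets a given compact set are bounded in $\R^{n,1}$. They are also bounded at the other real places, where $q$ is definite. Since $L$ is discrete in $L\otimes_\Z\R$, part 1 follows.

In part 2, both $v$ and $w$ lie in the positive definite space $x^\perp$ for a common point $x$ of the hyperplanes. The Cauchy--Schwarz inequality thus applies to them at every real place. So the element $\langle v,w\rangle-\langle v_j,v_l\rangle$ of $\fa$ satisfies the bounds in (c), and it is zero. For $j\ne l$ this is the assertion. For $j=l$ it gives $q(v-w)=0$, whence $v=w$.

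In part 3 the $w_j$ are pairwise orthogonal by part 2. By Witt's theorem there is an isometry $g$ of $q$ over $F$ with $gv_j=w_j$ for $j\ge1$. Changing the sign of $gv_0$ if necessary, we have $\det g=1$. Write $g=(g_{jl})_{0\le j,l\le n}$ in the basis $v_0,\dots,v_n$. Its columns $1,\dots,n$ are integral, and congruent modulo $\fa$ to those of the identity matrix. Hence the cofactor $m_j$ of $g_{j0}$ is integral and $m_j\equiv\delta_{j0}\bmod\fa$. With $Q={\rm diag}(q(v_0),\dots,q(v_n))$, the cofactor matrix of $g$ is ${}^tg^{-1}=QgQ^{-1}$. Therefore
\[
g_{j0}=\frac{q(v_0)}{q(v_j)}\,m_j .
\]
By \eqref{divisibility} this is integral and congruent to $\delta_{j0}$. So $g\in\Lambda(\fa)$, and we let $\gamma\in\Gamma$ be its lift. The only common point of the $P_{v_j}$ is $o$, so $x=\gamma o$.
\end{proof}

\begin{prop}\label{map-prop}
There are a surjective homomorphism $\Phi:W\to A$ and a continuous $\Phi$-equivariant map $f:\Hy^n\to\R^n$ such that
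\[
\Phi(\gamma e)=(f(\gamma o),e)\quad(\gamma\in\Gamma,\ e\in E),\qquad f^{-1}(\Z^n)=\Gamma o .
\]
\end{prop}

\begin{proof}
By Lemma \ref{hyperplane-lem} and the cocompactness of $\Gamma$, there is $\delta>0$ such that the hyperplanes of distinct vectors of the same $\cV_j$ are at distance greater than $2\delta$. Let $d_v$ be the signed distance to $P_v$, with the sign of $\langle v,\cdot\rangle$. Put $\eta(t)=t/(2\delta)$ for $|t|\le\delta$ and $\eta(t)=\frac12\sgn t$ otherwise. Define $f=(f_1,\dots,f_n)$ by
\begin{equation}\label{f-def}
f_j(x):=\sum_{v\in\cV_j}\bigl(\eta(d_v(x))-\eta(d_v(o))\bigr).
\end{equation}
A term vanishes unless $P_v$ comes within $\delta$ of the segment $[o,x]$, so the sum is locally finite. Reindexing it, and using that $\eta$ is odd, we get
\[
f(\gamma x)=f(x)+f(\gamma o)\quad(\gamma\in\Gamma),\qquad f(ex)=\bar ef(x)\quad(e\in E).
\]
Hence the stated formula defines a homomorphism $\Phi$, and $f$ is equivariant.

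We have $\eta(t)\equiv\frac12\bmod\Z$ for $|t|\ge\delta$, and $o$ lies on $P_{v_j}$. Thus, modulo $\Z$, the value $f_j(x)$ is $\eta(d_v(x))$ if $|d_v(x)|<\delta$ for some $v\in\cV_j$, and is $\frac12$ otherwise. So $f_j(x)\in\Z$ exactly when $x$ lies on a hyperplane of $\cV_j$. Part 3 of Lemma \ref{hyperplane-lem} now gives $f^{-1}(\Z^n)=\Gamma o$.

Consider the induced map $\Gamma\backslash\Hy^n\to\R^n/\Z^n$. The inverse image of $0$ is a single point, near which the functions $f_j=d_{v_j}/(2\delta)$ are local coordinates. The map therefore has degree $\pm1$, and so is surjective on fundamental groups. This means that $\Phi(\Gamma)=\Z^n$.
\end{proof}

\begin{thm}\label{construction-thm}
The group $\Pi:=\Phi^{-1}(B)$ is a spin lattice, normalized by $\omega$ and commensurable with $\Gamma$. The manifold $M:=\Pi\backslash\Hy^n$ is a double cover of a closed manifold. Its injectivity radius can be made arbitrarily large by the choice of $\fa$.
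\end{thm}

\begin{proof}
The group $\Pi^+:=\Phi^{-1}(B^+)$ has finite index in $W$ and lies in $G^0$. It is torsion-free, since $B^+$ and $\ker\Phi\subset\Gamma$ are. By Lemma \ref{flat-lem} and the surjectivity of $\Phi$, the group $\Pi$ has index two in $\Pi^+$ and is normalized by $\omega$.

Since $\tilde c^{\,2}=1$, the square of every element of $\Pi$ lies in $\Gamma$. So the injectivity radius of $M$ is at least half that of $\Lambda(\fa)\backslash\Hy^n$. The latter tends to infinity when $\fa$ is replaced by $3^m\fa$ and $m\to\infty$, because the groups $\Lambda(3^m\fa)$ form a decreasing sequence of normal subgroups of the cocompact lattice $\Lambda$ with trivial intersection.
\end{proof}

\section{Action of the involution on the manifolds}
We keep the notation of Theorem \ref{construction-thm} and compute the function $s$ of \eqref{sign-def}. The factor $2$ in \eqref{B-def} plays its role here. It forces all isolated fixed points to lie over $\Z^n$, where the fibres of $f$ are known.

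\begin{prop}\label{sign-prop}
We have $s(x)=1$ if $f(x)\in2\Z^n$, and $s(x)=0$ otherwise.
\end{prop}

\begin{proof}
Suppose that $s(x)\neq0$, and write
\[
\sigma:=s(x)\omega_x=\gamma\tilde c\,\omega,\qquad\gamma\in\Gamma,\quad\Phi(\gamma\tilde c)=(2t,\tilde c)\in B .
\]
The point reflection $\bar\sigma$ has trace $1-n$ on $\R^{n,1}$. The sign change induced by $\tilde c\,\omega$ has trace $1-n+2|c|$. These traces are congruent modulo $\fp$, since $\bar\gamma\in\Lambda(\fa)$. As $p$ is odd and $p>n$, we get $c=0$. Then $t\in2\Z^n$ by \eqref{B-def}. Equivariance gives $f(x)=f(\sigma x)=2t-f(x)$, so $f(x)=t\in2\Z^n$.

Conversely let $f(x)\in2\Z^n$. By Proposition \ref{map-prop} we have $x=\gamma o$ with $\gamma\in\Gamma$. Thus $\omega_x=\gamma\omega\gamma^{-1}$ belongs to $W$, and
\[
\Phi(\omega_x\omega^{-1})=(2f(x),1)\in4\Z^n\subset B .
\]
Hence $\omega_x\in\Pi\omega$, that is, $s(x)=1$.
\end{proof}

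\begin{prop}\label{count-prop}
We have $\displaystyle\sum_{x\in\Pi\backslash\Hy^n}s(x)=2^{n-4k}$.
\end{prop}

\begin{proof}
The restriction of $f$ to $\Gamma o$ is the map $W/E\to A/E=\Z^n$ induced by $\Phi$. Since $\Phi$ is surjective and $\Pi=\Phi^{-1}(B)$, it gives a bijection $\Pi\backslash\Gamma o\to B\backslash\Z^n$. By Proposition \ref{sign-prop} the sum is the number of $B$-orbits in $2\Z^n$. The subgroup $4\Z^n$ has $2^n$ orbits there. It has index $2^{4k}$ in $B$, and $B$ acts freely, so the number of $B$-orbits is $2^{n-4k}$.
\end{proof}

\section{The spin bordism class of the manifolds}
\subsection{Characteristic numbers}
We use the theorem of Anderson, Brown and Peterson \cite{ABP}: two closed spin $n$-manifolds are spin bordant if and only if they have the same Stiefel--Whitney numbers and the same $KO$-characteristic numbers. The latter are the values on the $KO$-fundamental class of certain universal integral polynomials in the exterior powers of the tangent bundle.

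\begin{thm}\label{class-thm}
Let $M$ be as in Theorem \ref{construction-thm}. Then $\ind(M,U)\equiv\dim U\pmod2$ for every $U$. In particular $\alpha(M)\neq0$. Moreover $M$ is spin bordant to $\Sigma^n$.
\end{thm}

\begin{proof}
For odd $n$ the central element $\omega$ acts on $\Delta$ by $\pm i$. For even $n$ we have $\varepsilon_o\omega=i\omega^2=-i$. With $d$ as in Lemma \ref{parity-lem}, both cases give $\tr(\varepsilon_o\omega\mid\Delta)=\pm2^{4k}di$. By Theorem \ref{fixed-thm} and Proposition \ref{count-prop},
\[
{\cal L}(U)=\pm\,2^{-n}\cdot2^{4k}di\cdot\dim U\cdot2^{n-4k}=\pm\,di\dim U .
\]
The first assertion follows from Lemma \ref{parity-lem}, and $U=\R$ gives $\alpha(M)\ne0$.

The homotopy sphere $\Sigma^n$ is stably parallelizable \cite{KM}. So the value of $U(T\Sigma^n)$ on its $KO$-fundamental class is $\dim U\cdot\alpha(\Sigma^n)$, which is again $\dim U$ modulo $2$. Thus $M$ and $\Sigma^n$ have the same $KO$-characteristic numbers. The Stiefel--Whitney numbers of $\Sigma^n$ vanish. So do those of $M$, because a double cover bounds the associated interval bundle. Hence $M$ and $\Sigma^n$ are spin bordant.
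\end{proof}

\subsection{Harmonic spinors and non-arithmetic examples}
\begin{thm}\label{spinor-thm}
Let $n\ge2$ be any integer. There is a closed connected hyperbolic spin $n$-manifold on which every Riemannian metric has a non-zero harmonic spinor if and only if $n\equiv1,2\pmod8$.
\end{thm}

\begin{proof}
If $\alpha(M)\ne0$, the index theorem gives a harmonic spinor for every metric on $M$. Such an $M$ is provided by Theorem \ref{class-thm} for $n\equiv1,2\pmod8$ with $n\ge9$, and by a surface of genus two with an odd spin structure for $n=2$. In every other dimension a closed hyperbolic spin manifold has $\alpha=0$, as recalled in Section 1. If it is connected, it then has a metric without non-zero harmonic spinors by \cite{ADH}.
\end{proof}

For the last theorem we use the interbreeding of Gromov and Piatetski-Shapiro, and the following three facts from \cite{GPS}. The fundamental group of a compact connected hyperbolic manifold with non-empty totally geodesic boundary is Zariski dense. Two arithmetic lattices with Zariski dense intersection are commensurable. Two forms over $F$ as in Section 2.3 give commensurable manifolds only if they are similar over $F$.

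\begin{thm}\label{nonarith-thm}
Let $n\ge9$ and $n\equiv1,2\pmod8$. There is a non-arithmetic closed connected hyperbolic spin $n$-manifold which is spin bordant to $\Sigma^n$.
\end{thm}

\begin{proof}
Take $F=\Q(\sqrt2)$ and
\[
q_0=-49\sqrt2\,x_0^2+x_1^2+\dots+x_{n-1}^2,\qquad q_a=q_0+ax_n^2\quad(a=1,7).
\]
Both $q_1$ and $q_7$ satisfy \eqref{divisibility}. They are not similar. Indeed, for odd $n$ they have even rank and different discriminants. For even $n$ the discriminants show that a similarity factor would be $7$ up to squares, and Witt cancellation would give $q_0\simeq7q_0$. Consider the prime above $7$ at which $\sqrt2\equiv3$. The form $q_0$ is unimodular there, so by Springer's theorem its reduction would be hyperbolic over $\F_7$. But its signed discriminant is $(-1)^{n/2}(-3)=3$ up to squares, and $3$ is not a square modulo $7$.

Choose $\fa$ and $\fp$ admissible for both forms, and let $M_a=\Pi_a\backslash\Hy^n$ be the resulting manifolds, built from the same group $B$. Put $P=P_{v_n}=e_n^\perp\cap\Hy^n$. Since $c_n=0$ for $c\in C$, the group $\Pi_a$ preserves $\cV_n$. By Lemma \ref{hyperplane-lem} the image $Y_a$ of $P$ in $M_a$ is a closed, embedded, two-sided hypersurface, with group
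\[
\Pi_P=\{\gamma\tilde c\mid\gamma\in\Gamma,\ \bar\gamma v_n=v_n,\ (f(\gamma o),\tilde c)\in B\}.
\]

We claim that $\Pi_P\subset G^0$ does not depend on $a$. The $\gamma\in\Gamma$ fixing $v_n$ are the lifts with $\gamma^{p^m}\to1$ of the elements of the congruence group of $q_0$ of level $\fa$, so they do not depend on $a$. For such $\gamma$ formula \eqref{f-def} becomes
\[
f_j(\gamma o)=\tfrac12\sum_{v\in\cV_j}\bigl(\sgn\langle v,\gamma o\rangle-\sgn\langle v,o\rangle\bigr).
\]
Only those $v$ contribute for which $P_v$ meets the segment $[o,\gamma o]\subset P$. By part 2 of Lemma \ref{hyperplane-lem} the sum is zero for $j=n$. For $j<n$ it involves only vectors orthogonal to $v_n$, and these depend only on $q_0$ and $\fa$. This proves the claim. So $Y_1$ and $Y_7$ are the same hyperbolic spin manifold $Y$.

Next we show that $Y$ does not separate $M_a$. The translates of the geodesic $\ell=P_{v_1}\cap\dots\cap P_{v_{n-1}}$ form a locally finite family, so $\ell$ projects to a closed geodesic. Orient it by $v_n$ at $o$. If $\ell$ meets $P_w$ with $w\in\cV_n$, part 3 of Lemma \ref{hyperplane-lem} gives $\gamma\in G^0$ which fixes $v_1,\dots,v_{n-1}$ and sends $v_n$ to $w$. This $\gamma$ preserves $\ell$ with its orientation, so $\ell$ crosses $P_w$ in the direction of $w$. The closed geodesic therefore has positive intersection number with $Y$.

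Cut $M_1$ and two copies of $M_7$ along $Y$, and glue the three connected pieces cyclically by the identity of $Y$. This gives a closed connected hyperbolic manifold $X$. If $X$ were arithmetic, it would be commensurable with both $M_1$ and $M_7$ by the facts quoted above. This is impossible, since $q_1$ and $q_7$ are not similar.

The manifold $X$ arises from $X_0=M_1\sqcup M_7\sqcup M_7$ by twice cutting along two copies of $Y$ and regluing crosswise. Each step is the effect of attaching $Y\times[-1,1]\times[0,1]$, compatibly with the orientations, to the cylinder on the manifold along tubular neighbourhoods of the two copies. The spin structures of the two copies agree, so the spin structure extends over this bordism. Hence $X$ has a spin structure with $[X]=[X_0]=3[\Sigma^n]$. Finally $2[\Sigma^n]=0$ by \cite{ABP}, since all characteristic numbers in dimension $n$ take values in $\Z/2$.
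\end{proof}

\begin{rem}
\begin{enumerate}
\item By Hitchin's theorem \cite{Hi}, a spin manifold of positive scalar curvature has $\alpha=0$. So our manifolds are not even spin bordant to manifolds of positive scalar curvature. They bound as unoriented manifolds.
\item The flat manifold $B\backslash\R^n$ also has $\alpha\ne0$, which explains the choice of $C$. Its harmonic spinors are parallel, and correspond to the vectors of $\Delta$ fixed by all $\tilde c$. For $j\in c$ the element $e_je_n$ anticommutes with $\tilde c$. Hence the $2^{4k}$-dimensional space on which $\varepsilon_o=1$ is the regular representation of $C$, and it contains exactly one fixed line.
\item The manifold $M$ is commensurable with a prescribed arithmetic manifold of simplest type, but need not cover it. We do not know whether every such manifold of dimension $n\equiv1,2\pmod8$ has a finite spin cover with $\alpha\neq0$.
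\end{enumerate}
\end{rem}

\end{document}
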